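\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\def\O{\mathcal{O}}
\def\cA{\mathcal{A}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cU{\mathcal{U}}
\def\cX{\mathcal{X}}
\def\cY{\mathcal{Y}}
\def\fU{\mathfrak{U}}
\def\A{\mathbb{A}}
\def\G{\mathbb{G}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\ct{c_{\mathrm{tame}}}
\def\cw{c_{\mathrm{wild}}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\Gr}{Gr}
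\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}

\title{A formula for the base change conductor of an abelian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a formula for the base change conductor of an arbitrary abelian variety over a complete discretely valued field with algebraically closed residue field. Its wild part is the integral over $r>0$ of the least tame base change conductor which the variety acquires over extensions whose ramification is concentrated near $r$. It follows that the wild part is at most a quarter of the Swan conductor, so that the potentially ordinary case treated by Chai and Kappen is extremal.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $K$ is a field which is complete for a discrete valuation $v$, with valuation ring $\O_K$ and uniformizer $\pi$, where $v(\pi)=1$. The residue field $k$ is algebraically closed of characteristic $p>0$, and $K$ may have characteristic $0$ or $p$. We write $\Gamma$ for the absolute Galois group of $K$ and $(\Gamma^r)$ for its upper ramification filtration. Let $A$ be an abelian $K$-variety of dimension $g$, and let $\Sw(A)$ be the Swan conductor of its rational Tate module $V_l(A)$, $l\neq p$. For a finite extension $E/K$, let $\cA_E$ be the N\'eron model of $A_E$, and let us set
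\[
\ell(E/K):=\mathrm{length}_{\O_E}\bigl(\Lie\cA_E/(\Lie\cA_K\otimes\O_E)\bigr),\qquad c(A,E/K):=\frac{\ell(E/K)}{[E:K]}\;.
\]

\begin{defi}[cf.\ \cite{Ch}, \cite{HN}]
The base change conductor of $A$ is $c(A):=c(A,L/K)$, where $L/K$ is any finite extension over which $A$ has semi-stable reduction. Its tame and wild parts are
\[
\ct(A):=\lim_n c(A,K(n)/K),\qquad \cw(A):=c(A)-\ct(A),
\]
where $n$ runs through the integers prime to $p$ and where $K(n)=K(\pi^{1/n})$.
\end{defi}

N\'eron models commute with unramified base change, so the case of a perfect residue field is included. Over a number field, the base change conductors are the local terms in the difference between the Faltings height and the stable Faltings height. The tame part is the sum of Edixhoven's jumps \cite{Ed}. It is read off from the action of roots of unity on Lie algebras, and for a Jacobian it is determined by the combinatorics of a regular model \cite{EHN}. The wild part is much harder to get at. Let us recall the main known formulas.

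\begin{thm}[Chai--Yu and de Shalit \cite{CY}, Chai--Kappen \cite{CK}, Eriksson--Halle--Nicaise \cite{EHN}]\label{known}
\leavevmode
\begin{enumerate}
\item The base change conductor of a $K$-torus is half the Artin conductor of its character group.
\item If $A$ has potentially ordinary reduction, then $c(A)$ is the refined Artin conductor of the character module of the formal group of $\cA_L$.
\item Let $A$ be the Jacobian of a curve of index one which acquires good reduction over a purely wild Galois extension. If the Galois quotient of the smooth model has only weak wild quotient singularities, then $\cw(A)=\Sw(A)/4$.
\end{enumerate}
\end{thm}

Kappen's theory of N\'eron models of formally finite type \cite{Ka} was developed with a view to (ii). In general, $c(A)$ cannot be expressed through a rational Galois representation, because it is not an isogeny invariant, cf.\ \cite{Ch} 6.10. For Jacobians, \cite{EHN} expresses it through intersection numbers on models over $K$ and over $L$. For general $A$, the literature known to us gives estimates, such as the bound by the discriminant of $L/K$ in \cite{Lu}, but no formula.

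In this paper we prove a formula which holds for every $A$. It reduces the wild part to the tame part, in the way in which the Swan conductor reduces to the tame part of the Artin conductor. For a finite separable extension $E/K$ with different $\mathfrak{d}_{E/K}$, let
\[
d(E):=v(\mathfrak{d}_{E/K})-1+\frac{1}{[E:K]},\qquad b(E):=\inf\{r>0\,;\,\Gamma^r\textup{ fixes }E\}
\]
be its logarithmic different and its largest break. One has $0\leq d(E)\leq b(E)$, and the two numbers are close when the ramification of $E/K$ is concentrated near its largest break.

\begin{defi}
Let $r>0$. We write $E\to r$ if $E$ runs through finite separable extensions of $K$ such that both $d(E)$ and $b(E)$ tend to $r$. The \emph{tame conductor of $A$ at level $r$} is
\[
\theta_A(r):=\liminf_{E\to r}\ \ct(A_E)\;.
\]
\end{defi}

Here $\ct(A_E)$ is formed with respect to the normalized valuation of $E$, so it lies between $0$ and $g$. Suppose that we replace it by $\dim(V/V^{\mathrm{Gal}(K^{\mathrm{sep}}/E)})$, for an Artin representation $V$ of $\Gamma$. Then we obtain the function $\dim(V/V^{\Gamma^{r+}})$, whose integral is the Swan conductor of $V$. Our main result says that the base change conductor obeys the same law.

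\medskip
\textbf{Theorem \ref{main} and Corollary \ref{swan}:}
\textit{For every abelian $K$-variety $A$, we have
\[
c(A)\;=\;\ct(A)+\int_0^\infty\theta_A(r)\,dr\;.
\]
The function $\theta_A$ is non-increasing and right continuous. If $r$ is rational, then $\theta_A(r)=\ct(A_E)$ for all members of a suitable sequence $E\to r$. Moreover,
\[
\theta_A(r)\leq\tfrac14\dim\bigl(V_l(A)/V_l(A)^{\Gamma^{r+}}\bigr),\qquad\textit{and hence}\qquad \cw(A)\leq\tfrac14\Sw(A)\;.
\]
Both inequalities are equalities if $A$ has potentially ordinary reduction.}
\medskip

Thus the values in Theorem \ref{known} (ii) and (iii) are the largest possible ones. The formula is not a closed expression in a character. In fact, $\theta_A$ can drop at places where the Galois representation has no break:

\begin{example}
Let $p=2$ and $K=k((t))$, let $s\geq1$ be odd, and let $n\geq1$. Let $A$ be the elliptic curve
\[
y^2+t^nxy+y=x^3+t^{-s}(t^nx+1)^2 ,
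\]
which is the twist of a curve with good supersingular reduction by a quadratic character of break $s$. Tate's algorithm gives $c(A)=\lceil\max(s/6,\,s/2-n)\rceil$. If $b(E)<s$, the same formula holds for $A_E$, with $s$ and $n$ replaced by $[E:K](s-d(E))$ and $[E:K]\,n$. By Theorem \ref{main} (i), it follows that $\theta_A(r)$ equals $1/2$ for $r<s-3n$, equals $1/6$ for $s-3n\leq r<s$, and vanishes for $r\geq s$. The numbers $1/2$ and $1/6$ are the tame conductors of the Kodaira types $\mathrm{I}_\nu^*$ and $\mathrm{II}$.
\end{example}

Let us outline the proof. The numbers $c(A,E/K)$ have a limit $\Phi(r)$ for $E\to r$, which passes from $\ct(A)$ to $c(A)$ as $r$ grows. We show that $\Phi$ is concave with right derivative $\theta_A$.

One inequality comes from varying the extension instead of the abelian variety. The equation $\lambda\tau^q+\tau^M=\pi$, with $q$ a power of $p$ and with $M>q$ prime to $p$, defines a wild extension when $\lambda$ is a unit and a tame extension when $\lambda=0$. In Section \ref{defsec} we prove that $\ell$ is upper semi-continuous in such families. For this we express $\ell$ as the dimension of a Greenberg scheme. Dimensions of this kind were used for the base change conductor in \cite{CLN}, and for semi-continuity of log canonical thresholds in \cite{Mu}.

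The opposite inequality is harder, since we have to produce extensions over which $\ct$ is as small as possible. We perturb an Eisenstein equation for $L$ at level $r$ by an indeterminate $x$, in the spirit of \cite{Fo} and \cite{AS}. This leads to a discrete valuation ring with residue field $k(x)$. In Section \ref{smoothsec} we show that over such a ring, after a finite extension of constants, group smoothening is insensitive to all further ramification. This is an analog for group schemes of Epp's theorem \cite{Ep}. Its proof uses valuation-independent leading terms of additive polynomials, an idea from \cite{DK}, and the fact that extracting $p$-th roots contracts degrees, which is also exploited in \cite{BMS}. In Section \ref{formulasec} we specialize $x$ and obtain the required extensions.

\tableofcontents

\section{N\'eron models and base change}

In this section we fix a chart of $A$, we describe tame base change, and we construct the function $\Phi$.

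\subsection{Discs and charts}
For finite extensions $E'/E/K$, separable or not, we have
\begin{equation}\label{chain}
c(A,E'/K)=c(A,E/K)+\frac{c(A_E,E'/E)}{[E:K]}\;.
\end{equation}
By \cite{BLR} 7.2/1, these numbers do not change when we enlarge the algebraically closed field $k$ by an extension of $K$ of ramification index one. To prove a relation between them, we may thus assume that $k$ is uncountable.

\begin{lem}\label{trace}
If $E/K$ is separable, then $c(A,E/K)\leq g\,v(\mathfrak{d}_{E/K})$.
\end{lem}
\begin{proof}
The norm $\Res_{E/K}A_E\to A$ extends to a homomorphism $\Res_{\O_E/\O_K}\cA_E\to\cA_K$, and on Lie algebras it is the trace. Hence $\mathrm{Tr}(a\xi)\in\Lie\cA_K$ for all $a\in\O_E$ and $\xi\in\Lie\cA_E$. This means that $\mathfrak{d}_{E/K}\cdot\Lie\cA_E\subseteq\Lie\cA_K\otimes\O_E$.
\end{proof}

By a \emph{disc} over $E$ we mean a point $\gamma\in A(\O_E[[T]][1/\pi])$ with $\gamma(0)=0$. The next lemma is an algebraic counterpart of the N\'eron property for test objects of formally finite type established in \cite{Ka}.

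\begin{lem}\label{disc}
Every disc over $E$ lies in $\cA_E(\O_E[[T]])$, and $\Lie\cA_E$ is the set of derivatives $\gamma'(0)$ of discs.
\end{lem}
\begin{proof}
The homomorphism $\O_E\to\O_E[[T]]$ is regular. By Popescu's theorem (\cite{St} Tag 07GC), it is a filtered colimit of smooth homomorphisms, so the N\'eron property gives the first statement. The second one follows because $\cA_E$ is smooth.
\end{proof}

We fix a finite Galois extension $L/K$, with group $G$, over which $A$ has semi-stable reduction. Let $\bar A$ be the special fiber of $\cA_L^0$. It is a semi-abelian variety with an action of $\Gamma$, and it does not change when $L$ is enlarged. We also fix a $G$-stable affine open neighborhood $\fU$ of the zero section in $\cA_L^0$. Its generic fiber descends to an affine open subscheme $U\subseteq A$. Let $\omega$ be a generator of the invariant $g$-forms on $\cA_K$.

\begin{lem}\label{chart}
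There exists an $\O_K$-scheme
\[
\cX=\Spec\O_K[X_1,\ldots,X_n]/(f_1,\ldots,f_{n-g})
\]
with generic fiber $U$ such that the following holds.
\begin{enumerate}
\item The $X_i$ generate $\O(\fU)^G$.
\item For every finite extension $E/K$, there are an open neighborhood $\cU_E\subseteq\cA_E$ of the zero section with generic fiber $U_E$ and a morphism $\cU_E\to\cX\otimes\O_E$ which extends the identity and which is bijective on $\O_E$-points.
\item Write the residue form $\omega_f=dX_1\wedge\dots\wedge dX_n/df_1\wedge\dots\wedge df_{n-g}$ as $u\cdot\omega$. Then $u/u(0)$ is a unit on every $\cU_E$.
\end{enumerate}
In particular, every disc over $E$ lies in $\cX(\O_E[[T]])$.
\end{lem}
\begin{proof}
The $\O_K$-algebra $\O(\fU)^G$ is finitely generated, and $\O(\fU)$ is integral over it. A system of generators embeds $U$ into an affine space. Since $\Omega^1_U$ is free, the conormal module becomes free after we add some coordinates which vanish on $U$. After adding one more coordinate, equal to $1$ on $U$, the ideal of $U$ has $n-g$ generators, cf.\ \cite{St} Tag 07CF and its proof. We scale them to have integral coefficients.

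The preimage of $\fU$ under $\cA_E\otimes\O_{EL}\to\cA_{EL}$ descends to an open subscheme $\cU_E$ of $\cA_E$. By integrality, a point of $U(E)$ lies in $\cX(\O_E)$ if and only if it lies in $\fU(\O_{EL})$; this proves (ii). The function $u$ is invertible on $U$, and the special fiber of $\fU$ is integral. Hence $u$ is a constant times a unit on $\fU$, which proves (iii).
\end{proof}

\subsection{Tame base change}
The following description of the jumps goes back to Edixhoven \cite{Ed}, cf.\ also \cite{HN} Chapter 6. We give a proof because we need the strict inequality $j_i<1$ in the wildly ramified case.

\begin{prop}\label{jumps}
There exist a basis $e_1,\ldots,e_g$ of $\Lie\cA_K$ and real numbers $j_i\in[0,1)$ such that for all $n$ prime to $p$, the vectors $\pi^{-\lfloor nj_i\rfloor/n}e_i$ form a basis of $\Lie\cA_{K(n)}$. At most $g-\dim\bar A^G$ of the $j_i$ are nonzero.
\end{prop}
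\begin{proof}
For $\xi\in\Lie A$, let $\nu(\xi)$ be the supremum of the numbers $a/n$ with $\pi^{-a/n}\xi\in\Lie\cA_{K(n)}$. All these lattices are bounded by $\Lie\cA_L$, so $\nu$ is an additive norm on $\Lie A$. It has an orthogonal basis $(e_i)$, which we scale such that $j_i:=\nu(e_i)\in[0,1)$. The lattice $\Lie\cA_{K(n)}$ is the sum of its $\mu_n$-eigenspaces. For the first statement, it therefore suffices to show that $\nu(\xi)\geq a/n$ implies $\pi^{-a/n}\xi\in\Lie\cA_{K(n)}$. After replacing $K$ by $K(n)$, we must show that $\nu(\xi)\geq0$ implies $\xi\in\Lie\cA_K$. We may assume that $k$ is uncountable.

Given $N$, we choose $0<a/n\leq1/N$ such that $\pi^{a/n}\xi\in\Lie\cA_{K(n)}$. Since $n$ is invertible, the formal completions of $\cA_{K(n)}$ and of its Lie algebra along their zero sections are $\mu_n$-equivariantly isomorphic as pointed formal schemes, by an isomorphism whose derivative is the identity. The line $T\mapsto T\xi$ thus yields a point $\gamma\in U(K[[T]])$ with $\gamma(0)=0$ and $\gamma'(0)=\xi$ such that $\gamma(\pi^{a/n}T)$ has integral coordinates. For $i<N$, the coefficient of $T^i$ in a coordinate of $\gamma$ lies in $K$ and has valuation $>-1$, so it is integral.

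Hence for every $N$, the points of $\cX(\O_K[T]/(\pi^N,T^N))$ with constant term $0$ and derivative $\xi$ form a nonempty $k$-variety. Over an uncountable algebraically closed field, an inverse sequence of nonempty varieties has a point. We obtain a disc with derivative $\xi$, and Lemma \ref{disc} applies.

For large $n$, the number of vanishing $j_i$ is the dimension of the $\mu_n$-invariants in the Lie algebra of the special fiber of $\cA_{K(n)}$. It is therefore at least the dimension of the image of the special fiber of $\cA_K^0$ in $\bar A$. Taking norms of points in $\cA_L^0(\O_L)$, we see that this dimension is at least that of $(\sum_{\sigma\in G}\sigma)\bar A$, which is $\dim\bar A^G$.
\end{proof}

\begin{cor}\label{half}
We have $\ct(A)=\sum j_i$ and $\ell(K(n)/K)\leq n\,\ct(A)$. For every $\varepsilon>0$ there is an $n$ with $\ct(A_{K(n)})\leq\frac12(g-\dim\bar A^G)+\varepsilon$.
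\end{cor}
\begin{proof}
Only the last statement needs an argument. The jumps of $A_{K(n)}$ are the fractional parts of the $nj_i$. We choose $n$ such that $p$ divides $n+1$ and such that all $(n+1)j_i$ are very close to integers. Then $\ct(A)+\ct(A_{K(n)})$ is very close to the number of nonzero $j_i$, so $K$ or $K(n)$ has the required property.
\end{proof}

\subsection{Extensions with concentrated ramification}
We use Herbrand functions of extensions which need not be Galois, cf.\ the appendix of \cite{De}. Let $E/K$ be separable of degree $e$. The function $\psi_{E/K}$ is convex with slopes $\geq1$, it is transitive in towers, and the group $\Gamma_E=\mathrm{Gal}(K^{\mathrm{sep}}/E)$ satisfies $\Gamma_E^{\psi_{E/K}(r)}=\Gamma^r\cap\Gamma_E$. The equality
\begin{equation}\label{psi}
\psi_{E/K}(r)=e\cdot(r-d(E))
\end{equation}
holds precisely for $r\geq b(E)$. In particular $b(E)/e\leq b(E)-d(E)$, so $E\to r$ forces $e\to\infty$. Let $\tau$ be a uniformizer of $E$ with minimal polynomial $F$. Then for $y>0$, the number $1+\psi_{E/K}^{-1}(ey)$ is the Gauss valuation of $F(\tau(1+z))$ for $v(z)=y$.

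\begin{lem}\label{pure}
Let $q$ be a power of $p$, and let $M$ be prime to $p$. Let
\[
F=F_0(h^q)+\tau^Mu\in\O_K[[\tau]],
\]
where $F_0$ is a power series over $\O_K$ and where $h/\tau$ and $u$ are units in $\O_K[[\tau]]$. Assume that $v(F(0))=1$ and that $F$ has order $e<M$ modulo $\pi$. Then $\O_K[[\tau]]/(F)$ is the valuation ring of an extension $E/K$ of degree $e$. If $q\to\infty$ while $M/e$ stays bounded, then eventually $E/K$ is separable with $d(E)=M/e-1$, and $b(E)-d(E)\to0$, uniformly in $F_0$, $h$ and $u$.
\end{lem}
\begin{proof}
Up to a unit, $F$ is an Eisenstein polynomial of degree $e$. Let $q=p^j$, and let us replace $\tau$ by $\tau(1+z)$ with $v(z)=y>0$. The second summand of $F$ changes by a series of valuation exactly $M/e+y$. The first one changes by a series of valuation at least $\mu(y)=\min_{0\leq i\leq j}(j-i+p^iy)$. Now $\mu(y)-y$ is non-decreasing in $y$, and it tends to infinity with $j$. Given $y_0>0$, for large $q$ the Gauss valuation of $F(\tau(1+z))$ is therefore $M/e+y$ for all $y\geq y_0$. So $\tau$ is a simple root, and we conclude by \eqref{psi}.
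\end{proof}

In particular, sequences $E\to r$ exist for every $r>0$.

\begin{prop}\label{Phi}
For every $r>0$, the limit $\Phi(r):=\lim_{E\to r}c(A,E/K)$ exists. The function $\Phi$ is non-decreasing and Lipschitz continuous. We have $\Phi\geq\ct(A)$, and $\Phi(r)=c(A)$ for $r\geq b(L)$.
\end{prop}
\begin{proof}
Let $E$ and $E'$ be finite separable extensions of $K$. The largest break of $EE'/E$ is at most $\psi_{E/K}(b(E'))$, so the different of this extension has $E$-valuation at most $1+\psi_{E/K}(b(E'))$. By \eqref{chain}, \eqref{psi} and Lemma \ref{trace}, we obtain
\[
c(A,E'/K)\leq c(A,E/K)+g\Bigl(\max(b(E),b(E'))-d(E)+\frac1{[E:K]}\Bigr).
\]
This implies the existence of the limit, as well as its monotonicity and its Lipschitz continuity. For the remaining statements, we take $E'=K(n)$ and $E'=L$.
\end{proof}

\section{Deformations of the base extension}\label{defsec}

We show that $\ell(E/K)$ can only go up under specialization of $\O_E$, and we draw the consequences for $\Phi$. These consequences are insensitive to enlarging $k$, so in this section we assume that $k$ is uncountable.

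\subsection{A dimension count}
For an $\O_K$-scheme $X$ of finite type, let $\Gr_NX$ be the Greenberg scheme over $k$ whose $k$-points are $X(\O_K/\pi^N)$. The following is a local version of a standard computation in motivic integration.

\begin{lem}\label{count}
Let $X\subseteq\A^n_{\O_K}$ be defined by a system $f$ of $n-m$ equations, and assume that $X_K$ is smooth of dimension $m$. Let $Y$ be a smooth separated $\O_K$-scheme of finite type, and let $h\colon Y\to X$ be a morphism which is an isomorphism on generic fibers. Assume that $\pi^\nu h^*\omega_f$ generates $\Omega^m_{Y/\O_K}$. Then the following holds for all large even $N$.
\begin{enumerate}
\item At every point coming from $Y(\O_K)$, the scheme $\Gr_NX$ has dimension $\geq Nm+\nu$.
\item If $h$ is surjective on $\O_K$-points, then $\dim\Gr_NX\leq Nm+\nu$.
\end{enumerate}
\end{lem}
\begin{proof}
For $y\in Y(\O_K)$, the complex
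\[
T_yY\xrightarrow{Dh}\O_K^n\xrightarrow{Df}\O_K^{n-m}
\]
is a short exact sequence over $K$. Let $j(y)$ and $e(y)$ be the lengths of the torsion in the cokernels of $Dh$ and of $Df$. By hypothesis, $e(y)-j(y)=\nu$. We choose $a$ which bounds $j$, such that $\pi^a$ lies in the Jacobian ideal of $X$ and such that $\pi^a$ kills the ideal of the diagonal in $Y\times_XY$. Let $N=2r$ with $r>2a$, and let
\[
Z\subseteq\Gr_NY\times\Gr_NX
\]
be the closed set of pairs $(y,x)$ with $h(y)\equiv x$ modulo $\pi^r$.

The fiber of $Z$ over $y$ is the kernel of $Df$ modulo $\pi^r$. It is irreducible of dimension $rm+e(y)$. Two points in the fiber over $x$ agree modulo $\pi^{r-a}$, and $2(r-a)\geq r$. Hence that fiber, if it is nonempty, is defined by linear congruences with matrix $Dh$, and it has dimension $rm+j(y)$. The functions $e$ and $j$ are constant on the fibers of both projections.

Let us stratify $\Gr_NY$, which is smooth of dimension $Nm$, by the value of $e$. Over an irreducible piece of dimension $D$, we obtain a subset of $Z$ whose image in $\Gr_NX$ has dimension $D+\nu$. In the situation of (ii), Hensel's lemma shows that these images cover $\Gr_NX$. For (i), we take the open stratum in the component containing $y$. Above it, $Z$ has a unique component of maximal dimension, and the closure of this component contains $(y,h(y))$.
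\end{proof}

\subsection{Semi-continuity}
Let $F\in\O_K[\lambda,\tau]$ be monic in $\tau$. For $\lambda\in\O_K$, we set $R_\lambda:=\O_K[\tau]/(F(\lambda,\tau))$.

\begin{prop}\label{semicont}
Assume that $R_0$ is the product of $\O_{E_0}$, for a finite extension $E_0/K$, with copies of $\O_K$. Then there exists a $\lambda\in\O_K$, with residue class different from $0$ and $1$, such that for every decomposition $R_\lambda=\O_{E_1}\times\dots\times\O_{E_l}\times R'$ we have
\[
\ell(E_1/K)+\dots+\ell(E_l/K)\leq\ell(E_0/K)\;.
\]
\end{prop}
\begin{proof}
Let $M$ be the degree of $F$ in $\tau$. We use the notation of Lemma \ref{chart}. The Weil restrictions $X_\lambda:=\Res_{R_\lambda/\O_K}(\cX\otimes R_\lambda)$ are the fibers of a scheme over $\O_K[\lambda]$ which is defined by $(n-g)M$ equations in $nM$ variables and which has a zero section. We apply $\Gr_N$ and Chevalley's semi-continuity theorem. It follows that for $\lambda$ in a dense open subset of $\Gr_N\A^1$, the dimension of $\Gr_NX_\lambda$ at zero is at most $\dim\Gr_NX_0$. Since $k$ is uncountable, one $\lambda$, with residue class as required, has this property for all $N$.

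Let $Y_\lambda$ be the product of the Weil restrictions to $\O_K$ of the $\cU_{E_i}$ and of $\cU_K\otimes R'$. It is smooth, and it maps to $X_\lambda$. On $\cU_E$, the form $\omega$ has a pole of order $\ell(E/K)$. Jacobian determinants of Weil restrictions are norms of the original ones. Hence Lemma \ref{count} applies to $Y_\lambda\to X_\lambda$, with
\[
\nu=\sum_i\ell(E_i/K)-M\,v(u(0))\;.
\]
The same holds for $\lambda=0$, and there $Y_0\to X_0$ is bijective on $\O_K$-points. We conclude by comparing part (i) of the lemma for $X_\lambda$ with part (ii) for $X_0$.
\end{proof}

\subsection{Concavity}

\begin{prop}\label{concave}
The function $\Phi$ is concave, and $\Phi(r)\leq(1+r)\ct(A)$. Its right derivative satisfies $\Phi'_+(r)\leq\theta_A(r)$ for all $r>0$.
\end{prop}
\begin{proof}
Let $q$ be a large power of $p$, and let $M_1,M_2>q$ be prime to $p$. We choose $\epsilon\in\{0,1\}$ such that $M=M_1+M_2+\epsilon$ is prime to $p$, and we apply Proposition \ref{semicont} to
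\[
F=(\tau(\tau-\lambda))^q+\tau^{M_1}(\tau-\lambda)^{M_2}(\tau-\lambda^2)^\epsilon-\pi\;.
\]
For $\lambda=0$, the nonzero roots of $F$ modulo $\pi$ are simple, and the factor at $\tau=0$ gives an extension $E_0$ of degree $2q$. For the value $\lambda$ provided by the proposition, the factors at $\tau=0$ and at $\tau=\lambda$ give extensions $E_1$ and $E_2$ of degree $q$. Hence
\[
c(A,E_1/K)+c(A,E_2/K)\leq 2c(A,E_0/K)\;.
\]
Let $q\to\infty$ and $M_i/q\to1+r_i$. By Lemma \ref{pure}, we have $E_i\to r_i$ and $E_0\to(r_1+r_2)/2$. Since $\Phi$ is continuous, it is concave.

Next we take $F=\lambda\tau^q+\tau^M-\pi$, with $M>q$ prime to $p$. Then $E_0=K(M)$. By Corollary \ref{half}, we obtain an extension $E'/K$ of degree $q$, defined by such an equation with $\lambda$ a unit, for which
\begin{equation}\label{step}
c(A,E'/K)\leq\frac Mq\,\ct(A)\;.
\end{equation}
For $q\to\infty$ and $M/q\to1+r$, this gives $\Phi(r)\leq(1+r)\ct(A)$.

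Finally, let $\eta>0$, and let $E/K$ be separable of degree $e$. We apply \eqref{step} and Lemma \ref{pure} over $E$. They yield an extension $E'/E$ whose logarithmic different and largest break differ from $\eta e$ by at most $1$, and for which $c(A_E,E'/E)\leq(\eta e+2)\ct(A_E)$. If $E\to r$, then $E'\to r+\eta$, by the transitivity of Herbrand functions. Now \eqref{chain} shows that $\Phi(r+\eta)-\Phi(r)\leq\eta\,\theta_A(r)$.
\end{proof}

\section{Smoothening over an imperfect residue field}\label{smoothsec}

In this section, $\kappa=k(x)$ is a rational function field. We let $O$ be a discrete valuation ring with residue field $\kappa$, together with a local homomorphism $\O_K[[s]]\to O$ which sends $s$ to a uniformizer. Valuations are normalized by $v(s)=1$.

Let $Q\in\O_K[[s']]$ be a positive power of $s'$ times a unit. The substitution $s=Q(s')$ defines
\[
O':=O\otimes_{\O_K[[s]]}\O_K[[s']] ,
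\]
which is a discrete valuation ring with uniformizer $s'$ and residue field $\kappa$. We call $O'$ a \emph{constant extension} of $O$. A composite of constant extensions is constant. Let $C$ be an algebraic closure of $k((s))$. We have $O'/(s)=\kappa\otimes_kk[[s']]/(s)$, and we embed $k[[s']]$ into $\O_C$. Every finite subset of $\O_C$ lies in $k[[s']]$ after a further constant extension.

A valuation ring $V$ of any rank which dominates $O$ is called \emph{admissible} if its residue field is separable over $\kappa$. Equivalently, $x$ is not a $p$-th power in that residue field. There is no condition on the ramification of $V$.

\begin{thm}\label{smooth}
Let $f\colon\cG_1\to\cG_2$ be a homomorphism of smooth separated commutative $O$-group schemes of finite type. Assume that their generic fibers are connected and that $f$ is smooth on generic fibers. After replacing $O$ by a constant extension, there exist a smooth $O$-group scheme $\cG$ and an affine homomorphism $\cG\to\ker f$ of finite type, which is an isomorphism on generic fibers, such that $\cG(V)$ has finite index in $(\ker f)(V)$ for every admissible $V$.
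\end{thm}

The proof is given in Section \ref{proofsec}, after some preparations.

\subsection{Additive functions}
Let $h$ be a function on a smooth $\kappa$-scheme whose differential over $\kappa$ vanishes. Then $h=\sum_{b=0}^{p-1}x^bh_b^p$ with unique functions $h_b$, which we call the \emph{roots} of $h$. By uniqueness, the roots of an additive function on a group are additive.

Let $H$ be a smooth connected commutative $\kappa$-group, and let $F\colon H\to\G_a^N$ be a homomorphism. Let $\cF_0$ be the $\kappa$-span of the components of $F$. Let $\cF_{j+1}$ be spanned by $\cF_j$ and by the roots of all $h\in\cF_j$ with $dh=0$. The \emph{type} of $F$ is the sequence $(\dim_\kappa d\cF_j)_{j\geq0}$, and we order types lexicographically. Types are non-decreasing sequences bounded by $\dim H$. Hence, for fixed $\dim H$, \emph{there is no infinite strictly increasing chain of types}. Indeed, the tuples of the indices at which the values $1,\ldots,\dim H$ are first reached would decrease strictly in a well-ordered set.

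A \emph{diagonal form} is a map $\Theta(z)=\sum_{i=1}^mc_iz_i^{q_i}$ with $c_i\in\kappa^N$ and $q_i=p^{n_i}$; the case $m=0$ is allowed. We call it \emph{anisotropic} if it has no nontrivial zero in a separable extension of $\kappa$. Given $\Theta$, we write $q=p^n$ for the largest $q_i$, with $q=1$ if $m=0$. We give the monomial $z^\alpha$ the \emph{weight} $|\alpha|:=\sum\alpha_i/q_i$. A \emph{triangular substitution} over a ring $B$ is a tuple $\chi\in B[z]^m$ such that all monomials in $\chi_i-z_i$ have weight $<1/q_i$. These substitutions form a group.

\begin{lem}\label{normal}
There exist a smooth homomorphism $z\colon H\to\G_a^m$ and an anisotropic diagonal form $\Theta$ such that, in the formal completion of $H$ along $Z:=(\ker z)^0$,
\[
F=\Theta(z)+(\textup{terms of weight}>1)\in\kappa[[z]]^N .
\]
The type of $F$ is $(\#\{i\,;\,n_i\leq j\})_j$. Every point of $\ker F$ with values in a separable extension of $\kappa$ lies in $\ker z$.
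\end{lem}
\begin{proof}
We choose $z_i\in\cF_{n_i}$ such that for every $j$, the $dz_i$ with $n_i\leq j$ form a basis of $d\cF_j$. Every element of $\cF_j$ is a linear combination of these $z_i$ plus a sum $\sum x^bh_b^p$ with $h_b\in\cF_{j+1}$. By iteration, we obtain an expansion $F=\sum_i\sum_{j\geq n_i}c_{ij}z_i^{p^j}$ at the origin. So $F$ factors through $H/Z$, and the expansion holds along $Z$. We set $c_i:=c_{in_i}$.

Suppose that $\Theta(a)=0$ over a separable extension. We choose a formal curve through the origin on which $z_i=a_iT^{q/q_i}$. On this curve, $F$ vanishes to order $>q$. Since
\[
\ord_T\Bigl(\sum_b x^bh_b^p\Bigr)=p\min_b\ord_Th_b ,
\]
it follows inductively that the elements of $\cF_j$ vanish to order $>q/p^j$. Applying this to $z_i$, we get $a_i=0$. Similarly, if a function with zero differential vanishes at a separable point, then so do its roots; this gives the last statement.
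\end{proof}

\begin{lem}\label{dicho}
Let $\Theta$ be an anisotropic diagonal form. Assume that $H$ has a dense open subscheme $\Spec B[z]$ on which $F=\Theta+(\textup{terms of weight}<1)$. Then either the type of $F$ is strictly larger than $(\#\{i\,;\,n_i\leq j\})_j$, or $F=\Theta\circ\chi$ for a triangular substitution $\chi$ over $B$.
\end{lem}
\begin{proof}
Let $\cE_0=\cF_0$, and let $\cE_{j+1}$ be spanned by the roots of the $h\in\cE_j$ with $dh=0$. The elements of $\cE_j$ have weight $\leq p^{-j}$; we write $h^*$ for the part of weight $p^{-j}$ of $h\in\cE_j$. Let $\cE_j^*$ be defined in the same way, starting from $\Theta$. It consists of $\kappa$-linear combinations of the monomials $z_i^{q_i/p^j}$ with $n_i\geq j$.

We claim that $d\cE_j^*$ is spanned by the $dz_i$ with $n_i=j$. If not, let $j$ be minimal such that this fails. Then $\cE_j^*$ has a common zero whose coordinates with $n_i=j$ do not all vanish. Every element of $\cE^*_{j-1}$ with zero differential vanishes there. By minimality, we can adjust the coordinates with $n_i=j-1$ so that all of $\cE_{j-1}^*$ vanishes. Continuing downwards, we obtain a nontrivial zero of $\Theta$, which is impossible.

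Let $m_j:=\#\{i\,;\,n_i=j\}$. Assume that $h\mapsto h^*$ maps $\cE_l$ onto $\cE_l^*$ for $l\leq j$, and that $\dim d\cE_l=m_l$ for $l<j$; this holds for $j=0$. For $h\in\cE_l$, the form $dh$ does not involve the $dz_i$ with $n_i<l$, and its part in the $dz_i$ with $n_i=l$ is $dh^*$. Hence the sum of the spaces $d\cE_l$, $l\leq j$, is direct. It follows that $\cF_j=\sum_{l\leq j}\cE_l$ and that $\dim d\cE_j\geq m_j$. If this inequality is strict, then the type of $F$ is larger. Otherwise, $dh=0$ is equivalent to $dh^*=0$ for $h\in\cE_j$. Since taking roots commutes with taking leading parts, our assumption then holds for $j+1$.

It remains to treat the case where equality holds for all $j$. Then all iterated roots of the elements of $\cE_{n+1}$ have zero differential. These elements thus vanish to infinite order at the origin, so $\cE_{n+1}=0$. We choose $w_i\in\cE_{n_i}$ with $dw_i^*=dz_i$. As in the proof of Lemma \ref{normal}, we find $F=\Theta'(w)$ for a diagonal form $\Theta'$ with the same exponents as $\Theta$. Comparing leading parts gives $\Theta=\Theta'(w^*)$. Since $w_i^*-z_i$ only involves variables $z_l$ with $n_l>n_i$, the homogeneous substitution $w^*$ is invertible. We take $\chi=(w^*)^{-1}\circ w$.
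\end{proof}

\subsection{An approximation problem}
Let $\Theta$ be anisotropic, and let $B$ be a smooth integral $\kappa$-algebra. We let $h\in B$ act on $B^m$ through $(h^{q/q_i})_i$ and on $B^N$ through $h^q$. Then $\Theta\colon B^m\to B^N$ is an injective homomorphism of finite $B$-modules. After shrinking $\Spec B$, it has a linear retraction $\Pi=(\Pi_i)$; in this case we call $B$ \emph{split}.

The next lemma excludes an infinite sequence of smaller and smaller dilatations. It is the place where we need $C$ to be algebraically closed.

\begin{lem}\label{approx}
Let $B$ be split, and let $\delta>0$ be rational. Let $F=\Theta+F_0\in(B\otimes_k\O_C)[z]^N$, where $F_0$ has weight $<1$. There exist $\beta\in\O_C$ with $\eta:=v(\beta^q)\leq\delta$ and a triangular substitution $\chi$ over $B\otimes_k\O_C$ with the following properties.
\begin{enumerate}
\item The tuple $F^\sharp:=\beta^{-q}(F\circ\chi)(\beta^{q/q_1}z_1,\ldots,\beta^{q/q_m}z_m)$ has coefficients in $B\otimes_k\O_C$.
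\item Either $\eta=\delta$, or the reduction of $F^\sharp$ in $B[z]^N$ is not the composite of $\Theta$ with a triangular substitution.
\end{enumerate}
\end{lem}
\begin{proof}
The ring $B$ is a localization of a finitely generated $k$-algebra $B_0$. After inverting one element, we may assume that $F$ is defined over $B_0\otimes\O_C$ and that $\Pi(B_0^N)\subseteq B_0^m$. We filter $B_0$ by the degree in a fixed system of generators. An element of degree $D$ is a combination of finitely many fixed monomials, with coefficients which are $q$-th powers of elements of degree $\leq D/q$. Hence
\begin{equation}\label{gauge}
q_i\deg\Pi_i(h)\leq\deg h+\mathrm{const}.
\end{equation}
We extend $\Pi_i$ to $(B_0\otimes\O_C)[z]^N$ by sending $(h\otimes a)z^\alpha$ to $(\Pi_i(h)\otimes a^{1/q_i})z^{\alpha/q_i}$ if $q_i$ divides $\alpha$, and to zero otherwise. We still have $\Pi\circ\Theta=\mathrm{id}$, and \eqref{gauge} still holds for the degree in $B_0$.

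For rational $\eta\in[0,\delta]$, let $w_\eta$ be the Gauss valuation with $w_\eta(z_i)=\eta/q_i$. Then $w_\eta(\Pi_ih)\geq w_\eta(h)/q_i$. Let us say that a triangular substitution $\chi$ over $B_0\otimes\O_C$ \emph{reaches} $\eta$ if $w_\eta(F\circ\chi)\geq\eta$. This means that for $|\alpha|<1$, the coefficient of $z^\alpha$ in $F\circ\chi$ has valuation $\geq\eta(1-|\alpha|)$; it is condition (i). We claim that if $\eta$ is reached, then it is reached by a substitution whose degree is bounded independently of $\eta$.

For $|\alpha|<1/q_i$, let $\Sigma_{i\alpha}$ be a $k$-linear complement in $\O_C$ of the ideal $\{v\geq\eta(1/q_i-|\alpha|)\}$. We may compose $\chi$ on the right with triangular substitutions $\chi'$ satisfying $w_\eta(\chi'_i)\geq\eta/q_i$ for all $i$. Treating the indices in order of decreasing $q_i$, we can thereby arrange that the coefficient of $z^\alpha$ in $\chi_i-z_i$ lies in $B_0\otimes\Sigma_{i\alpha}$. On the other hand,
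\[
\chi_i+\Pi_i(F_0\circ\chi)=\Pi_i(F\circ\chi)
\]
has $w_\eta$-valuation $\geq\eta/q_i$. So $\chi_i-z_i$ is the coefficientwise projection of $-\Pi_i(F_0\circ\chi)$ to the spaces $B_0\otimes\Sigma_{i\alpha}$. Let $D:=\max_iq_i\deg\chi_i$, and let $\rho<1$ bound the weights in $F_0$. Then \eqref{gauge} gives $D\leq\rho D+\mathrm{const}$, which proves the claim.

Thus $\eta$ is reached if and only if a fixed finite system of inequalities $v(P_j(a))\geq\rho_j\eta$, with polynomials $P_j$ and rational numbers $\rho_j>0$, has a solution $a$ in a fixed power of $\O_C$. By quantifier elimination for algebraically closed valued fields, the supremum of these $\eta$ is rational. By compactness of the Berkovich polydisc, the system belonging to the supremum has a solution in a valued extension of $C$. By model completeness \cite{Ro}, it has one in $\O_C$. So there is a largest $\eta$ which is reached, say by $\chi$. We choose $\beta$ accordingly.

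Suppose that $\eta<\delta$ and that the reduction of $F^\sharp$ is $\Theta\circ\chi'$, with $\chi'$ triangular. Applying $\Pi$, we see that $\chi'$ is defined over $B_0$. Let $\Delta$ be the scaling $z_i\mapsto\beta^{q/q_i}z_i$. Then $\chi\circ\Delta\circ\chi'^{-1}\circ\Delta^{-1}$ is triangular over $B_0\otimes\O_C$, and for it all the inequalities for $|\alpha|<1$ are strict. This contradicts the maximality of $\eta$.
\end{proof}

\subsection{Proof of Theorem \ref{smooth}}\label{proofsec}
We make finitely many constant extensions, and we keep the notation $O$. The element $s$ remains the original uniformizer. For $t>0$ in the value group, let $\cG_2(t)$ be the dilatation of $\cG_2$ whose points are those congruent to zero modulo $I_t:=\{v\geq t\}$. Its special fiber is $\G_a^N$. Its coordinates are fixed parameters along the zero section of $\cG_2$, divided by a generator of $I_t$. We write $f_t$ for the pullback of these coordinates under $f$.

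A \emph{model of level $t$} is a smooth $O$-group scheme $H$ with connected fibers, together with an affine homomorphism $H\to\cG_1$ which is an isomorphism on generic fibers. We require that $f$ maps $H$ to $\cG_2(t)$, and that $H(V)\cap(\ker f)(V)$ has finite index in $(\ker f)(V)$ for all admissible $V$. The \emph{type} of $H$ is the type of the induced homomorphism $H_\kappa\to\G_a^N$. Models and their types are preserved by constant extensions. We show that there are models of arbitrarily large level.

\smallskip
\textit{Step 1: Existence of a model.}
Let $Z$ be the largest smooth subgroup of $\ker f_\kappa$. It contains all points of $\ker f_\kappa$ with values in separable extensions of $\kappa$, cf.\ \cite{CGP} C.4.1. Let $J$ be the ideal of $Z^0$ in $\cG_1$. We claim that there is an integer $j$ such that $J(P)^j\subseteq sV$, for all admissible $V$ and all $P\in(\ker f)(V)$ whose reduction lies in $Z^0$.

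If not, we find pairs $(V_j,P_j)$ with $J(P_j)=(y_j)$ and $s\in(y_j^j)$. Let $(D,P,y)$ be their ultraproduct for a non-principal ultrafilter. Then $s$ lies in the maximal ideal of the valuation ring $D[1/y]$. The residue field $\kappa'$ of this ring carries a valuation whose residue field is that of $D$, so $\kappa'$ is separable over $\kappa$. Hence the $\kappa'$-point induced by $P$ lies in $Z$. It specializes into $Z^0$, so it lies in $Z^0$. This is absurd, since $y$ is a unit in $D[1/y]$.

After a constant extension, the dilatation of $\cG_1$ along $Z^0\otimes O/I_{1/j}$ is therefore a model of level $1/j$.

\smallskip
\textit{Step 2: Charts.}
Let $H$ be a model of level $t_0$, and let $z$, $\Theta$ and $Z$ be given by Lemma \ref{normal} for $H_\kappa\to\G_a^N$. We choose an affine open subscheme $Y_0\subseteq H$ on which $f_{t_0}$ and lifts of the $z_i$ are defined. We take it so small that the locus $z=0$ in its special fiber is a nonempty open subscheme $\Spec B$ of $Z$, with $B$ split, and that $f_{t_0}-\Theta(z)$ lies, on the special fiber, in the ideal generated by the monomials of weight $>1$. We lift the coefficients of $\Theta$ to the original ring $O$. For admissible $V$ and $a\in(\Frac V)^m$, we have
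\begin{equation}\label{indep}
v(\Theta(a))=\min_iq_iv(a_i)\;.
\end{equation}
Indeed, among the indices attaining the minimum, let $i$ have the largest $q_i$. After division by $a_i^{q_i}$, the left hand side reduces to a value of $\Theta$ at a nonzero vector.

A \emph{chart of level} $t>t_0$ is a smooth affine $O$-scheme $Y\to Y_0$ with the same generic fiber as $Y_0$, whose special fiber is an affine $m$-space over $\Spec B$, and such that
\[
Y(V)=\{P\in Y_0(V)\,;\,f(P)\in\cG_2(t)(V)\}
\]
for all admissible $V$. We claim that a chart of level $t$ is open in a model of level $t$.

Let $\tilde H$ be the group smoothening of $H\times_{\cG_2}\cG_2(t)$, cf.\ \cite{BLR} 7.1/5. It is affine over $H$. Its universal property gives a morphism from $Y$ to the preimage $\tilde Y$ of $Y_0$ in $\tilde H$. The local rings of $\tilde Y$ at the generic points of its special fiber are admissible. So every function on $Y$ is regular on $\tilde Y$, and hence $Y=\tilde Y$. The identity component $H'$ of $\tilde H$ has a special fiber which surjects onto $Z$, so $Y\subseteq H'$.

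By Lemma \ref{normal}, the points $P\in H(V)\cap(\ker f)(V)$ with reduction in $Z$ form a subgroup of finite index. Let $P$ be such a point. The local ring $V'$ of $Y\otimes V$ at the generic point of the closed fiber is an admissible valuation ring. Let $P'\in Y(V')$ be the tautological point. Then $P+P'$ reduces to a generic point of $Z$, so $P+P'\in Y(V')$. Thus $P\in H'(V')$. Since $H'$ is affine over $H$, it follows that $P\in H'(V)$. So $H'$ is a model.

\smallskip
\textit{Step 3: A first chart.}
Let $0<\delta\leq1$. We call a chart $Y$ of level $t$ \emph{$\delta$-prepared} if its completed coordinate ring is given as a restricted power series ring $S\langle z\rangle$, where $S$ is a formally smooth lift of $B$, and if
\[
f_t=\Theta(z)+F_0+F_1 .
\]
Here $F_0$ has weight $<1$, while $F_1$ consists of terms of weight $\geq1$ with coefficients in $I_\delta S$.

Let $\varepsilon$ be the valuation of the present uniformizer of $O$. After a constant extension, we choose $\beta\in O$ with $0<\eta:=v(\beta^q)<\varepsilon$. Let $Y$ be obtained from $Y_0$ by adjoining the fractions $z_i/\beta^{q/q_i}$. If $f_{t_0}(P)\equiv0$ modulo $I_\eta$, then all $z_i(P)$ lie in the maximal ideal of $V$, by Lemma \ref{normal}. By \eqref{indep}, the congruence is then equivalent to $q_iv(z_i(P))\geq\eta$ for all $i$. So $Y$ is a chart of level $t_0+\eta$. In the new coordinates, $f_{t_0+\eta}$ reduces to $\Theta$. Hence $Y$ is $\delta$-prepared for some $\delta>0$.

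\smallskip
\textit{Step 4: Passing to the next chart.}
Let $Y$ be $\delta$-prepared of level $t$. We claim that, after a constant extension, there is either a $\delta$-prepared chart of level $t+\delta$, or a model whose type is strictly larger than that of $H$.

Smooth affine schemes have unique infinitesimal lifts, so $S/I_\delta\cong B\otimes_kk[[s']]/I_\delta$. We can therefore apply Lemma \ref{approx} to a lift of $\Theta+F_0$ from $(B\otimes\O_C/I_\delta)[z]^N$ to $(B\otimes\O_C)[z]^N$. After a constant extension, we lift $\chi$ to $S$ and $\beta$ to $O$, preserving the valuation of $\beta$. Let $Y'$ be the dilatation of $Y$ whose completion is $S\langle z'\rangle$, where
\[
z=\chi(\beta^{q/q_1}z'_1,\ldots,\beta^{q/q_m}z'_m) .
\]
It is algebraic, since it only depends on $\chi^{-1}$ modulo a power of $s$. The substitution $\chi$ changes $\Theta+F_0$ only by terms of weight $<1$. Thus, by part (i) of the lemma, $f_{t+\eta}=\Theta(z')+F_0'+F_1'$ has the shape described in Step 3, with the same $\delta$.

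Let us check that $Y'$ is a chart. Let $P\in Y(V)$ be a point with $\mu:=\min_i q_iv(z_i'(P))<0$; note that $\mu\geq-\eta$. At $P$, the term $\Theta(z')$ has valuation $\mu$, by \eqref{indep}. A term of weight $|\alpha|<1$ has valuation $\geq|\alpha|\mu>\mu$. A term of $F_1'$ has valuation $\geq\delta+|\alpha|(\mu+\eta)-\eta\geq\delta+\mu$. Hence $f(P)\notin\cG_2(t+\eta)(V)$, as required.

If $\eta=\delta$, we are in the first case of the claim. Otherwise, part (ii) of Lemma \ref{approx} and Lemma \ref{dicho} show that the model containing $Y'$ has larger type than $H$.

\smallskip
\textit{Step 5: Conclusion.}
We repeat Step 4 as long as its first case occurs, and we return to Step 2 with the new model whenever its second case occurs. Types cannot increase forever. So after finitely many steps we obtain a model whose level $t$ exceeds any given bound.

Let $I_a$ kill the cokernel of $\Lie f$, and let us take $t\geq2a$. Let $H'$ be the identity component of the group smoothening of $\cG_1\times_{\cG_2}\cG_2(t)$. Our model maps to $H'$, so $H'$ is a model too. Every vector in $\Lie\cG_2(t)$ is the image of some $\xi\in I_{t-a}\Lie\cG_1$. By dilating a smooth curve through the zero section of $\cG_1$, we obtain a smooth curve with tangent vector $\xi$ on which $f$ is linear modulo $I_{2(t-a)}\subseteq I_t$. This curve maps to $\cG_2(t)$, and therefore $\xi\in\Lie H'$. It follows that $H'\to\cG_2(t)$ is smooth. Its kernel $\cG$ has the desired properties. \hfill\qed

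\section{The conductor formula}\label{formulasec}

We return to the normalization $v(\pi)=1$.

\subsection{Extensions with small tame conductor}

\begin{prop}\label{small}
Let $r>0$ be rational. There exists a sequence $E\to r$ along which $\ct(A_E)$ is constant and at most $\Phi'_+(r)$.
\end{prop}

\begin{proof}
\textit{Step 1: A perturbed Eisenstein equation.}
Let $P\in\O_K[T]$ be the minimal polynomial of a uniformizer of $L$, and let $e_L$ be its degree. For a sufficiently divisible integer $n$, we set $S=s^n$ and $W=s^{(1+r)ne_L}$. Let $O$ be the localization of
\[
R_0:=\O_K[[s]][x]/(P(S)-xW)
\]
at the prime ideal $(s)$. It is a discrete valuation ring with uniformizer $s$ and residue field $\kappa=k(x)$. Let $\tilde O$ be its integral closure in $L\otimes_K\Frac O$. We claim that $\tilde O/(s)$ is reduced.

Let us expand $P(S+s^l\zeta)=xW+\sum_{j\geq1}P_j(S)s^{lj}\zeta^j$. The monomials in $P_j(S)$ have distinct valuations. Hence $v(P_j(S))$ does not depend on $n$, and for $n$ sufficiently divisible we can choose $l$ such that the sum over $j\geq1$ has Gauss valuation $v(W)$. Since $r>0$, the residue class of $\pi/S^{e_L}$ lies in $k$. So $W^{-1}P(S+s^l\zeta)$ reduces to $x+\bar P(\zeta)$, with $\bar P\in k[\zeta]$ non-constant. This polynomial is irreducible over $\kappa$. Thus $P$ has a root in an extension of the completion of $O$ of ramification index one. The claim follows because $L/K$ is Galois.

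Consequently, for admissible $V$, the finite free $V$-algebra $V\otimes_O\tilde O$ has a reduced closed fiber. It is therefore integrally closed in $L\otimes_K\Frac V$.

\smallskip
\textit{Step 2: A smooth model of $U$.}
Let $\cG_1:=\Res_{\tilde O/O}(\cA_L\otimes\tilde O)$. Let $\cG_2$ be the N\'eron model over $O$ of $(\Res_{L/K}A_L)/A$, and let $f\colon\cG_1\to\cG_2$ extend the projection. We apply Theorem \ref{smooth}, and we let $\cY\subseteq\cG$ be the preimage of $\Res_{\tilde O/O}(\fU\otimes\tilde O)$. It is a smooth affine model of $U$ with a zero section. After the constant extension, $O$ and $R_0$ have the same description as before, except that $S$ and $W$ are now powers of $s$ times units in $\O_K[[s]]$. Let $e_0$ be the order of $\pi$ in $O$, so that $W$ has order $(1+r)e_0$. By Step 1 and Lemma \ref{chart} (i), we have
\begin{equation}\label{incl}
\cX(V)\subseteq(\ker f)(V)\quad\textup{and}\quad\cX(V)\cap\cG(V)\subseteq\cY(V)
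\end{equation}
for all admissible $V$.

We spread $\cY$ out to a smooth affine scheme
\[
\cY=\Spec R[Y_1,\ldots,Y_N]/I
\]
with zero section $Y=0$, where $R=R_0[1/h]$ with $h\notin(s)$. We may assume that $\cY[1/\pi]=U\otimes R[1/\pi]$. We may also assume that $\det\Lie\cA_K\otimes R=s^{\ell_0}\det\Lie\cY$ for an integer $\ell_0$, where $\Lie\cY$ denotes the tangent space along the zero section.

Let us choose $x_0\in\O_K$ such that $h$ does not vanish at the closed point $s=0$, $x=x_0$, and let us set $y:=x-x_0$. For integers $a,b\geq1$ with $b$ prime to $p$, the substitution $s=\tau^a$, $y=\tau^b$ defines an $R$-algebra
\[
\O_{a,b}:=\O_K[[\tau]]/\bigl(P(S(\tau^a))-(x_0+\tau^b)W(\tau^a)\bigr).
\]
It is the valuation ring of an extension $E_{a,b}/K$ of degree $ae_0$. By the N\'eron property, $\Lie\cY\otimes\O_{a,b}$ is contained in $\Lie\cA_{E_{a,b}}$. If $\lambda(a,b)\geq0$ is the length of the quotient, then
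\begin{equation}\label{length}
\ell(E_{a,b}/K)=a\ell_0+\lambda(a,b)\;.
\end{equation}

\smallskip
\textit{Step 3: A uniform bound for discs.}
We claim that there is an integer $C_1$ with the following property. If $a\geq C_1b$, then every vector in $\Lie\cA_{E_{a,b}}$ is the derivative of a disc whose coordinates $Y_i$ lie in $y^{-C_1}\O_{a,b}[[T]]$.

If not, then for every $j$ there is a counterexample $(a_j,b_j,\xi_j)$ to this statement with $C_1=j$. We choose discs $\gamma_j$ with derivatives $\xi_j$. Let $D$ be a non-principal ultraproduct of the discrete valuation rings $\O_{a_j,b_j}[[T]]_{(\tau)}$, and let $V:=D[1/y]$. Since $a_j\geq jb_j$, the valuation ring $V$ dominates $O$. Its residue field carries a valuation for which the value of $y$ is not divisible by $p$. So $V$ is admissible.

For $\alpha\in\O_K$, the discs $\gamma_j(\alpha T)$ define a point of $\cX(V)\subseteq(\ker f)(V)$. Since $\cG(V)$ has finite index and since $k$ is infinite, there are $\alpha$ and $\alpha'$ with $\alpha-\alpha'$ a unit such that the discs $\gamma_j(\alpha T)-\gamma_j(\alpha'T)$ define a point of $\cG(V)$. By \eqref{incl}, this point lies in $\cY(V)$. Thus, for infinitely many $j$, the coordinates of these discs become integral after multiplication by one fixed power of $y$. Their derivatives are $(\alpha-\alpha')\xi_j$. After rescaling $T$ by a unit, we obtain a contradiction.

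\smallskip
\textit{Step 4: Independence of $a$.}
We claim that there is a constant $C_2$ such that $\lambda(a,b)$ does not depend on $a$ for $a\geq C_2b$. We will write $\lambda(b)$ for this common value.

Since $\cY$ is smooth, there is an $R$-algebra endomorphism $\rho$ of $R[Y]$ with $\rho\equiv\mathrm{id}$ modulo $I$ and with $\rho(I)\subseteq I^2$. We fix generators of $I$ and polynomial identities which express these two facts. Let $\delta\geq1$ bound all degrees occurring in them, and let $C_2:=2\delta C_1+1$.

Let $a'\geq a\geq C_2b$. Modulo $\tau^a$, the $R$-algebras $\O_{a,b}$ and $\O_{a',b}$ are both equal to $k[\tau]/(\tau^a)$, with $s=0$ and $y=\tau^b$. Let $\gamma$ be the coordinate vector of a disc as in Step 3 over one of the two rings. We lift $y^{C_1}\gamma$ modulo $\tau^a$ to the other ring, without constant term, and we divide by $y^{C_1}$. On the resulting vector, the generators of $I$ vanish to $\tau$-adic order $\nu\geq a-\delta C_1b>\delta C_1b$. An application of $\rho$ changes the vector by an integral one, of order at least $\nu-\delta C_1b$, and it raises the order $\nu$ to at least $2\nu-\delta C_1b$. So the iteration converges to a disc over the other ring which has the same polar part as $\gamma$.

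By Lemma \ref{disc} and Step 3, the Lie algebras of the two N\'eron models therefore have the same image in $(\tau^{-C_1b}k[[\tau]]/k[[\tau]])^N$. Since $\Lie\cY$ is a direct summand of $R^N$, these images have lengths $\lambda(a,b)$ and $\lambda(a',b)$.

\smallskip
\textit{Step 5: The slope of $\Phi$.}
Let $a\geq C_2$. The tame extension of $E_{a,1}$ of degree $b$ is $E_{ab,b}$. Hence $\lambda(b)=b\lambda(1)+\ell(E_{ab,b}/E_{a,1})$, and so
\begin{equation}\label{sigma}
\sigma:=\lim_{b\to\infty}\frac{\lambda(b)}b=\lambda(1)+\ct(A_{E_{a,1}})\;.
\end{equation}
Let $0\leq\eta<1/(C_2e_0)$. We let $a$ run through the powers of $p$, and we choose $b$ prime to $p$ such that $b/(ae_0)\to\eta$. Lemma \ref{pure} applies with $q=a$ and $M=b+a(1+r)e_0$, and it shows that $E_{a,b}\to r+\eta$. By \eqref{length}, we obtain
\[
\Phi(r+\eta)=\lim\frac{a\ell_0+\lambda(b)}{ae_0}=\frac{\ell_0}{e_0}+\sigma\eta\;.
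\]
Thus $\Phi_+'(r)=\sigma$. By \eqref{sigma}, the sequence $E_{a,1}\to r$ has the required properties.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{main}
Let $A$ be an abelian $K$-variety. The function $\theta_A$ is non-increasing and right continuous, and it vanishes for large $r$. Moreover, the following holds.
\begin{enumerate}
\item For every $r>0$, we have $\displaystyle\lim_{E\to r}c(A,E/K)=\ct(A)+\int_0^r\theta_A(t)\,dt$.
\item We have $\displaystyle c(A)=\ct(A)+\int_0^\infty\theta_A(r)\,dr$.
\item If $r>0$ is rational, then $\ct(A_E)=\theta_A(r)$ for all members of a suitable sequence $E\to r$.
\end{enumerate}
\end{thm}
\begin{proof}
By Proposition \ref{concave}, the function $\Phi$ is concave and $\Phi'_+\leq\theta_A$. By Proposition \ref{small}, equality and statement (iii) hold at rational numbers. For arbitrary $r$, let $r_j$ be rational numbers decreasing to $r$. We choose $E_j$ with $\ct(A_{E_j})=\Phi'_+(r_j)\leq\Phi'_+(r)$ such that $d(E_j)$ and $b(E_j)$ are within $1/j$ of $r_j$. Then $E_j\to r$, so $\theta_A(r)=\Phi'_+(r)$ in general. This gives the first assertions.

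By Propositions \ref{Phi} and \ref{concave}, we have $\ct(A)\leq\Phi(r)\leq(1+r)\ct(A)$, and $\Phi(r)=c(A)$ for large $r$. Statements (i) and (ii) follow by integration.
\end{proof}

\subsection{Consequences}
We write $\Gamma^{r+}$ for the closure of the union of the groups $\Gamma^t$ with $t>r$.

\begin{cor}\label{swan}
For all $r>0$, we have $\theta_A(r)\leq\frac14\dim(V_l(A)/V_l(A)^{\Gamma^{r+}})$. Consequently,
\[
c(A)-\ct(A)\leq\tfrac14\Sw(A)\;.
\]
If $A$ has potentially ordinary reduction, then all these inequalities are equalities.
\end{cor}
\begin{proof}
Let $w(r):=g-\dim\bar A^{\Gamma^{r+}}$. By \cite{SGA} 2.4, the representation $V_l(A)$ is an extension of the dual of the Tate module of the toric part of $\bar A$ by $V_l(\bar A)$. Hence $\dim(V_l(A)/V_l(A)^{\Gamma^{r+}})=2w(r)$, and $\Sw(A)=2\int_0^\infty w(r)\,dr$.

Let $E\to r$, and let $E'$ be the compositum of $E$ with the fixed field of $\Gamma^{r+}$ in $L$. The absolute Galois group of $E'$ acts on $\bar A$ through a subgroup of the image of $\Gamma^{r+}$. By Corollary \ref{half}, for every $\varepsilon>0$ there is a tame extension $E''/E'$ with $\ct(A_{E''})\leq w(r)/2+\varepsilon$. Since
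\[
d(E)\leq d(E'')\leq b(E'')\leq\max(b(E),r),
\]
we still have $E''\to r$. So $\theta_A(r)\leq w(r)/2$, and Theorem \ref{main} gives the second inequality.

Now let $A$ be potentially ordinary, and let $X$ be the character module of the formal group of $\bar A$. Its Swan conductor is $\int w=\Sw(A)/2$. By its definition in \cite{CK}, the refined Artin conductor of $X$ differs from $\Sw(X)/2$ by at most $g$. We apply Theorem \ref{known} (ii) over $K(n)$, divide by $n$ and let $n$ tend to infinity. Since $c(A_{K(n)})/n\to\cw(A)$ and $\Sw(A_{K(n)})=n\Sw(A)$, we get $\cw(A)=\Sw(A)/4$. Thus the right continuous functions $\theta_A\leq w/2$ have the same integral, so they agree.
\end{proof}

\begin{cor}
If $A$ has semi-stable reduction over the finite Galois extension $L/K$, then
\[
c(A)\leq(1+b(L))\,\ct(A)\;.
\]
In particular, $A$ has semi-stable reduction if and only if all its jumps vanish.
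\end{cor}
\begin{proof}
For $r>b(L)$, we have $c(A)=\Phi(r)\leq(1+r)\ct(A)$. Moreover, $c(A)$ vanishes precisely when the reduction is semi-stable, cf.\ \cite{EHN} Section 3.
\end{proof}

\begin{remark}
Let $A$ be the Jacobian of a curve of index one. By \cite{EHN} Section 6, each $\ct(A_E)$ is an explicit function of the dual graph of a regular model over $\O_E$ with strict normal crossings, labelled by the genera and the multiplicities of the components. Theorem \ref{main} therefore expresses the full base change conductor of $A$ through such graphs, with no hypothesis on the potential reduction of the curve or on quotient singularities.
\end{remark}

\end{document}
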